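# SPHERICAL DESIGNS WITH RATIONAL COORDINATES: EXISTENCE AND MINIMAL SIZE

Claude

*Autonomous unpublished manuscript*

We prove that for all $d$ and $t$ the sphere $S^d$ carries a spherical $t$-design whose points are distinct and have rational coordinates. We also determine the growth of the smallest such design. On the circle it has $t^te^{O(t)}$ points, and on a sphere of fixed dimension $d\ge2$ it has $e^{\Theta(t)}$ points. For $d\ge4$ every size beyond an exponential bound occurs, whereas for $d\le 3$ the size must satisfy divisibility conditions. The designs are unions of rings, as are the product designs of spherical harmonic regression, but the Fourier coefficients of the rings are adjusted instead of being set to zero.

**1. Introduction.** Equally weighted point sets on the sphere are used for numerical integration and for fitting spherical harmonic expansions. Following Delsarte, Goethals and Seidel [5], a finite set $X\subset S^d\subset\mathbb R^{d+1}$ is a *spherical $t$-design* if

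$$(1.1)\qquad \frac1{|X|}\sum_{x\in X}P(x)=\mu(P)$$

for all polynomials $P$ of degree at most $t$, where $\mu(P)$ is the mean of $P$ over $S^d$. Seymour and Zaslavsky [11] proved that such sets exist. Bondarenko, Radchenko and Viazovska [3] showed that they exist with every size $N\ge C_dt^d$, and Xu and Xu [13] obtained designs with $54t^2$ points on $S^2$.

These proofs rest on continuity and give no control of the field of the coordinates. Since the equations (1.1) have rational coefficients, one may ask for a *rational* design, that is, a design contained in $\mathbb Q^{d+1}$. Such a design can be stored and verified without rounding. The closest earlier work is that of Cui, Xia and Xiang [4]. They constructed rational designs on rational convex polytopes, and spherical designs in which all coordinates except the first are rational. To our knowledge, the existence of rational spherical designs of arbitrary strength has remained open, even on the circle.

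Our starting point is the construction of Dette, Melas and Pepelyshev [6], who obtain optimal designs for spherical harmonic regression by placing regular polygons on the latitudes of a quadrature formula (see also [9]). A ring of points enters (1.1) only through its first $t$ Fourier coefficients and its size, so each ring can be exchanged independently of the others. Regular polygons with more than four vertices are not available on the rational circle, but this freedom of exchange is. We use it to prove that the least size $N(d,t)$ of a rational $t$-design on $S^d$ is finite and satisfies

$$(1.2)\qquad \log N(1,t)=t\log t+O(t),\qquad \log N(d,t)=\Theta(t)\quad(d\ge2\text{ fixed}).$$

Section 2 contains the notation and a short proof of existence. In Section 3 we pass from real and $p$-adic designs to rational ones at the cost of a factor $e^{O(t)}$ in size, and we state the matching lower bounds. Section 4 gives an example and a comparison with product designs, and Section 5 lists some remaining questions. The arithmetic lemmas and the lower bounds are proved in the Appendix.

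## 2. Rings and rational designs.

Throughout, $d\ge1$ is fixed, $t\ge2$, and $C$ denotes constants that depend only on $d$ and may change from line to line. The *height* of a reduced fraction $a/b$ is $\max(|a|,|b|)$. Rational numbers and matrices are called *moderate* if their heights are at most $\exp(t^C)$. By Cramer's rule, a solvable linear system of size at most $t^C$ with moderate entries has a moderate solution. We write $v_p$ and $|\cdot|_p$ for the $p$-adic valuation and absolute value, and use maximum norms for vectors.

The mean of a monomial vanishes unless all its exponents are even, and

$$\mu(x^{2\beta})=\frac{\prod_i(2\beta_i-1)!!}{(d+1)(d+3)\cdots(d+2|\beta|-1)}.$$

Hence $\mu$ extends linearly to polynomials over $\mathbb Q_p$. It remains orthogonally invariant, because invariance is a polynomial identity and the real points of the orthogonal group are Zariski dense.

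Let $f(x)$ be the vector of the functions $x^\alpha-\mu(x^\alpha)$ with $1\le|\alpha|\le t$ and $\alpha_{d+1}\le1$, and let $n\le t^C$ be its length. These functions form a basis of the polynomials of degree at most $t$ and mean zero on the sphere. Thus (1.1) reads

$$(2.1)\qquad \sum_{x\in X}f(x)=0 .$$

A nonempty multiset satisfying (2.1) is called a *design with repetitions*. For orthogonal $g$ we have $f(gx)=\rho(g)f(x)$ on the sphere. The entries of the matrix $\rho(g)$ are polynomials in $g$ of degree at most $t$ with moderate coefficients.

Let $T=\{\zeta\in\mathbb Q(i):|\zeta|=1\}$ be the rational circle. For a finitely supported function $F:T\to\mathbb Z$ put $\hat F(m)=\sum_\zeta F(\zeta)\zeta^m$. We identify nonnegative functions with multisets, and call $F$ *symmetric* if $F(\zeta^{-1})=F(\zeta)$. Let $g_\pi(\zeta)$ be the rotation by $\zeta$ in the coordinate plane $\pi$. Then

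$$(2.2)\qquad \rho(g_\pi(e^{i\theta}))=\sum_{m=0}^t(\Pi_{\pi,m}\cos m\theta+\Pi'_{\pi,m}\sin m\theta)$$

with moderate matrices $\Pi_{\pi,m},\Pi'_{\pi,m}$, and $\sum_m\Pi_{\pi,m}=I$. Therefore the contribution of the ring $\{g_\pi(\zeta)x:\zeta\in F\}$ to (2.1) depends on $F$ only through $\hat F(0),\ldots,\hat F(t)$.

We first use this fact to separate repeated points. The counting step is the classical one for the Prouhet–Tarry–Escott problem ([8], Chapter XXI).

LEMMA 2.1. *Suppose that there is a rational $t$-design with repetitions of size $M$ on $S^d$. Then for some integer $k'$ with $1\le k'\le Ct^2\log^2(Mt)$ there is a rational $t$-design with $k'M$ distinct points, no two of them antipodal.*

PROOF. Choose Gaussian primes $\varpi_1,\ldots,\varpi_s$ above the first $s$ primes congruent to $1$ modulo $4$. Let $U\subset T$ consist of the $2^s$ products of subsets of the numbers $\varpi_j/\bar\varpi_j$. These products are distinct, no two are opposite, and they have a common denominator $\Delta\le\exp(Cs^2)$. For $k$-subsets $H\subset U$, the vector $(\hat H(1),\ldots,\hat H(t))$ takes at most $(2k\Delta^t+1)^{2t}$ values.

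Put $k=\lceil C_1t^2s^2\rceil$ and $s=\lceil C_2\log(Mt)\rceil$. If first $C_1$ and then $C_2$ are large enough, the number of values is less than $2^k$, and $2^s\ge4Mk^3$. The number of $k$-subsets is at least $(2^s/k)^k\ge2^kk!(2Mk)^k$. Hence more than $k!(2Mk)^k$ of them share one value. By the sunflower lemma of Erdős and Rado [7], such a family contains $2Mk+1$ sets whose pairwise intersections all coincide. Removing the common intersection leaves $2Mk+1$ disjoint sets of one size $k'\in[1,k]$ with the same Fourier coefficients up to order $t$.

Let $x_1,\ldots,x_M$ be the given design and fix a coordinate plane $\pi$. Rational rotations are dense in $SO(d+1)$ by the Cayley transform, so we may assume that no $x_i$ is orthogonal to $\pi$. Replace $x_1,x_2,\ldots$ in turn by rings $g_\pi(H_i)x_i$, where $H_i$ is one of the disjoint sets. At each step there are at most $2Mk$ values of $\zeta$ for which $g_\pi(\zeta)x_i$ is equal or antipodal to a point of an earlier ring. One of the sets avoids all these values, and we take it as $H_i$. By (2.2) the matrix $A=\sum_{\zeta\in H_i}\rho(g_\pi(\zeta))$ does not depend on $i$. The sum of $f$ over the new points is therefore $A\sum_if(x_i)=0$. $\square$

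THEOREM 2.2. *For every $d$ and $t$ there is a rational spherical $t$-design on $S^d$.*

PROOF. The origin is interior to the convex hull of $f(S^d)$, since otherwise a nonzero polynomial with mean zero would be nonnegative on $S^d$. Rational points are dense in $S^d$, so the origin is a convex combination of finitely many vectors $f(x)$ with rational $x$. The weights can be taken rational. Clearing denominators gives a design with repetitions, and Lemma 2.1 applies. $\square$

COROLLARY 2.3. *For spherical harmonic regression of any order $q$ on $S^2$, there is a design with equal weights at distinct rational points that is optimal for all of Kiefer's $\Phi_p$ criteria.*

PROOF. A spherical $2q$-design has the same information matrix as the uniform distribution, which is optimal for these criteria by Theorem 2.1 of [6]. $\square$

**3. Rational designs of small size.** Clearing denominators gives poor control of the size. To obtain (1.2) we first solve (2.1) approximately, both over $\mathbb R$ and at finitely many primes, and then remove the error by adjusting rings. The two lemmas below are proved in the Appendix. The ring in the first one acts as an absorber, in the sense of the absorption method in combinatorics [10].

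LEMMA 3.1. *There is a moderate positive integer $c_0$ with the following property. For every integer $h\ge1$ there is a symmetric multiset $F$ in $T$ such that:*

(A) *$|F|\le C^th^2$, and $13^{t^2}\hat F(m)\in\mathbb Z$ for $1\le m\le t$.*

(B) *For each $\alpha\in c_05^{-h}\mathbb Z$ with $|\alpha|\le1/c_0$, there is a symmetric multiset $F_\alpha$ in $T$ with*

$$(3.1)\qquad |F_\alpha|=|F|,\qquad \hat F_\alpha(m)=\hat F(m)+\alpha,\quad m=1,\ldots,t .$$

Fix a sufficiently large even integer $a=a(d)$, and define

$$(3.2)\qquad Q=\begin{cases}2^{at}\prod_{p\equiv3\ (4)}p^{v_p((2t)!)},&d=1,\\ 2^{at},&d=2,3,\\ 1,&d\ge4.\end{cases}$$

Call $N$ *admissible* if $d\le3$ and $N=Q$, or if $d\ge4$ and $N\in\{2^{at},3^{at}\}$. Let $e_1$ be the first unit vector.

LEMMA 3.2. *Let $N$ be admissible, let $D\ge2$ be an integer and let $0<\varepsilon<1$. There are rational points $x_1=e_1,x_2,\ldots,x_N$ on $S^d$, with coordinates of height at most $(D/\varepsilon)^{t^C}$, such that $v=\sum_if(x_i)$ satisfies $|v|\le\varepsilon$ and $v\in D\mathbb Z_p^n$ for every prime $p\ne5$ dividing $D$.*

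THEOREM 3.3. *We have $N(1,t)\le C^tt^t$. For $d\ge2$ and every integer $R\ge C^t$, there is a rational spherical $t$-design on $S^d$ with exactly $QR$ points.*

PROOF. In Steps 1–3 we construct a rational design with repetitions of size $NR$, for every admissible $N$ and every $R\ge C^t$. Step 4 removes the repetitions.

*Step 1: a basis of matrices.* Let $\mathcal A$ be the algebra spanned over $\mathbb Q$ by the matrices $\rho(g)$ of rational rotations. For skew-symmetric $A$, the matrix

$$\det(I+A)^t\rho\big((I-A)(I+A)^{-1}\big)$$

is a polynomial in $A$ of degree at most $(d+1)t$. Suppose that a linear form vanishes on it whenever the entries of $A$ above the diagonal lie in $\{0,\ldots,(d+1)t\}$. Then the form vanishes for all $A$, and hence on $\mathcal A$. So $\mathcal A$ has a basis $\rho(\gamma_1),\ldots,\rho(\gamma_r)$ with moderate rotations $\gamma_l$ and $r\le n^2$.

Put $\Theta=\sum_\pi(I-\Pi_{\pi,0})$, the sum being over all coordinate planes. Interpolation in (2.2) shows that $\Theta\in\mathcal A$. For an invariant inner product, $\Pi_{\pi,0}$ is the orthogonal projection onto the vectors fixed by the rotations in $\pi$. A vector in the kernel of $\Theta$ is thus fixed by $SO(d+1)$. It must be zero, because the vectors $f(x)$ span $\mathbb R^n$ and their averages over the group vanish. Hence $\Theta$ is invertible, and the moderate matrices

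$$B_l=\Theta\rho(\gamma_l),\qquad l=1,\ldots,r,$$

form a basis of $\mathcal A$. Since rotations act transitively on the sphere, the vectors $B_lf(e_1)$ span $\mathbb Q^n$. There are therefore linear forms $\lambda_l$ with moderate coefficients such that

$$(3.3)\qquad y=\sum_l\lambda_l(y)B_lf(e_1)\qquad\text{for all }y\in\mathbb Q^n .$$

*Step 2: adjustable sets of rotations.* Let $h$ and $F$ be as in Lemma 3.1, and suppose that

$$(3.4)\qquad \tbinom{d+1}2\,r\,|F|\le R.$$

Let $\boldsymbol\alpha=(\alpha_1,\ldots,\alpha_r)$ have entries allowed in (B). Form the multiset of the rotations $g_\pi(\zeta)\gamma_l$ for all $\pi$, all $l$ and all $\zeta\in F_{\alpha_l}$. Add copies of the identity until its size is $R$, and call the result $G_{\boldsymbol\alpha}$. By (2.2) and (3.1),

$$(3.5)\qquad \sum_{g\in G_{\boldsymbol\alpha}}\rho(g)=\sum_l(\beta_l+\alpha_l)B_l ,$$

where the rational numbers $\beta_l$ do not depend on $\boldsymbol\alpha$. For $\boldsymbol\alpha=0$ the left side is a combination of $I$ and the moderate matrices $\Pi_{\pi,m}\rho(\gamma_l)$. Its coefficients lie in $13^{-t^2}\mathbb Z$ and are at most $R$ in absolute value.

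We can therefore fix a moderate multiple $c\ge2\max(N,n,r)$ of $c_0$, independent of $h$ and $R$, with two properties. First, $c\beta_l\in\mathbb Z$ and $|\beta_l|\le cR$. Second, all entries of the $B_l$ and all coefficients of the $\lambda_l$ lie in $c^{-1}\mathbb Z\cap[-c,c]$.

*Step 3: removal of the error.* Apply Lemma 3.2 with $D=c^4$ and $\varepsilon=c^{-7}R^{-1}$. Let $M_i\le R^{t^C}$ be a common denominator of the entries of $f(x_i)$. Let $M_i'$ be the part of $M_i$ composed of primes $p\ne5$ dividing $c$, and let $M_i''$ be the part coprime to $5c$. Take the least integers $h_1$ and $h$ with

$$5^{h_1}\ge c^3\varepsilon^{-1}\max_iM_i,\qquad 5^h\ge c^45^{h_1}\max_iM_i .$$

Then $h\le t^C\log R$, so (3.4) holds for $R\ge C^t$. This fixes $F$ and the numbers $\beta_l$.

By the Chinese remainder theorem there are integers $a_{il}$ with $0\le a_{il}<c^3M_i$ and

$$a_{il}\equiv0\pmod{c^3M_i'},\qquad a_{il}\equiv-5^{h_1}\beta_l\pmod{M_i''}.$$

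Put $\alpha_{il}=5^{-h_1}a_{il}$, so that $|\alpha_{il}|\le\varepsilon$, and consider

$$(3.6)\qquad y=\sum_{i,l}(\beta_l+\alpha_{il})B_lf(x_i)=\sum_l\beta_lB_lv+\sum_{i,l}\alpha_{il}B_lf(x_i).$$

At a prime not dividing $5c$, every term of the first expression is integral. At a prime $p\neq5$ dividing $c$, every term of the second lies in $c^2\mathbb Z_p^n$. Hence $y\in c^2\mathbb Z[1/5]^n$. We also have $|y|_5\le c^25^{h_1}\max_iM_i$, and the second expression gives $|y|\le c^4R\varepsilon$. It follows that

$$\lambda_l(y)\in c5^{-h}\mathbb Z,\qquad|\lambda_l(y)|\le nc^5R\varepsilon\le\frac1{2c}.$$

Now replace $\alpha_{1l}$ by $\alpha_{1l}-\lambda_l(y)$. All the numbers $\alpha_{il}$ are allowed in (B). Since $x_1=e_1$, identity (3.3) shows that the sum (3.6) becomes zero. By (3.5), the $NR$ rational points

$$gx_i,\qquad g\in G_{(\alpha_{i1},\ldots,\alpha_{ir})},\quad i=1,\ldots,N,$$

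form a design with repetitions.

*Step 4: distinct points.* We now have designs with repetitions of size $QR$ for every $R\ge C^t$. For $d\ge4$ this follows by taking unions, since $2^{at}$ and $3^{at}$ are coprime.

For $d=1$ we use $v_p((2t)!)\le2t/(p-1)$ and Mertens' estimate

$$(3.7)\qquad \sum_{p\le x,\ p\equiv3\ (4)}\frac{\log p}p=\frac12\log x+O(1).$$

They give $Q\le C^tt^t$, and the first assertion follows from Lemma 2.1.

Let $d\ge2$. Lemma 2.1 gives a rational design $Y$ without repeated or antipodal points whose size is a multiple of $Q$ and at most $C^t$. Fix $y_0\in Y$. Let $X$ be a rational design with repetitions of size $QR'\le C^t$, where $R'\equiv1\pmod{|Y|}$. For each entry $x$ of $X$ choose a rational orthogonal matrix $g_x$ with $g_xy_0=x$, for example a reflection or the identity.

The rotations fixing $y_0$ form a connected group in which the rational ones are dense, and each point of $Y\setminus\{y_0\}$ has an infinite orbit under this group. Composing the $g_x$ successively with such rotations, we can make the sets $g_x(Y\setminus\{y_0\})$ pairwise disjoint. The sum of $f$ over their union $Y'$ is $-\sum_{x\in X}f(x)=0$. Thus $Y'$ is a rational design with $QR'(|Y|-1)$ distinct points, and $\gcd(|Y|,|Y'|)=Q$.

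Every multiple of $Q$ exceeding $|Y||Y'|$ is a nonnegative integer combination of $|Y|$ and $|Y'|$. Disjoint unions of rationally rotated copies of $Y$ and $Y'$ complete the proof. $\square$

The exponential growth in Theorem 3.3 cannot be avoided, and neither can a divisibility condition when $d\le3$. The next result is proved in the Appendix. Its 2-adic counting argument adapts the one used by Arkhipov [1] for the Hilbert–Kamke problem.

THEOREM 3.4. *Let $N$ be the size of a rational $t$-design on $S^d$, with or without repetitions.*

(A) *If $d=1$, then $v_p(N)\ge2\lfloor t/(p+1)\rfloor-\log_pt$ for every prime $p\equiv3\pmod4$, and $N\ge C^{-t}t^t$.*

(B) *If $d\ge2$, then $N\ge2^{t/4}/(Ct)$.*

(C) *If $d=2$ or $d=3$, then $v_2(N)\ge t/4-\log_2t-C$.*

Theorems 3.3 and 3.4 together prove (1.2).

## 4. Further discussion.

4.1. *Strength four on the circle.* The square is a rational 3-design on $S^1$, and the regular pentagon is a real 4-design. For a rational point $(x,y)$ of the circle, the parametrization of Pythagorean triples shows that the numerator of $xy$ is divisible by $12$ and its denominator is coprime to $6$. A 4-design satisfies $\sum x^2y^2=N/8$. Hence the size of every rational 4-design on the circle is a multiple of $8\cdot144=1152$.

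4.2. *Comparison with product designs.* In a product design on $S^2$ every ring is itself a $t$-design on its circle. Two rational points on a circle of latitude differ by a rotation from $T$. By Theorem 3.4(A), a single rational ring of this kind has at least $C^{-t}t^t$ points, while Theorem 3.3 gives a design on the whole sphere with at most $C^t$ points. For large $t$, the smallest rational designs on $S^2$ are therefore not product designs.

**5. Conclusions and some open questions.** Rational spherical designs exist in every dimension and for every strength. Their minimal size is determined by (1.2) up to a factor $e^{O(t)}$ on the circle, and up to the constant in the exponent on the other spheres. We have not settled the following questions.

1. Does $t^{-1}\log N(d,t)$ converge for $d\ge2$? Lemma 3.1 costs an exponential factor, so our method does not identify a limit.

2. What is the exact greatest common divisor of the sizes of rational $t$-designs for $d\le3$? For $d=2,3$ our results show that it is a power of two with exponent $\Theta(t)$.

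## APPENDIX: TECHNICAL DETAILS

PROOF OF LEMMA 3.1. Put $z=(3+4i)/5$ and $w=(5+12i)/13$. Embed $\mathbb Q(i)$ in $\mathbb Q_5$ so that $v_5(z)=-1$. Then $w$ is a 5-adic unit and not a root of unity. Write $[\zeta]$ for the indicator of $\zeta$, and $\hat F$ for $(\hat F(1),\ldots,\hat F(t))$.

Let $L\subset\mathbb Z_5^t$ be spanned over $\mathbb Z_5$ by the vectors $\omega_k=(w^{km})_{m=1}^t$ with $|k|<t$. By Lagrange interpolation, $L$ contains the $m$th unit vector multiplied by $\prod_{m'\ne m}(w^m-w^{m'})$. Since $v_5(w^k-1)\le v_5(w^4-1)+v_5(k)$ for $k\neq0$, we get $L\supset5^e\mathbb Z_5^t$ for some $e\le Ct$. Put $b=5^{e+t}$ and $Z=\operatorname{diag}(z,\ldots,z^t)$. Then $bZL\subset L$.

*Claim.* Let $\tau\in5^{-s}\mathbb Z^t$, and let $J\ge s+e$ and $A\ge0$ be integers. There are integers $a_{jk}\in[A,A+b)$ such that

$$(A.1)\qquad F=\sum_{j=0}^J\sum_{|k|<t}a_{jk}\big([z^jw^k]+[z^{-j}w^{-k}]\big)$$

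satisfies $\hat F-\tau\in13^{-t^2}\mathbb Z^t$.

To prove the claim, note that $\tau\in Z^JL$. The term $(j,k)$ contributes $a_{jk}Z^j\omega_k$ to $\hat F$ modulo $\mathbb Z_5^t$. We subtract these terms from $\tau$ for $j=J,J-1,\ldots,1$. If the remainder is $Z^j\sum_k\ell_k\omega_k$ modulo $\mathbb Z_5^t$, with $\ell_k\in\mathbb Z_5$, choose $a_{jk}\equiv\ell_k\pmod b$. The next remainder lies in $bZ^jL+\mathbb Z_5^t\subset Z^{j-1}L+\mathbb Z_5^t$. Finally put $a_{0k}=A$. The last remainder is rational and 5-integral, and its denominators divide $13^{t^2}$. This proves the claim.

Next we isolate a single frequency $m$. Apply the claim with $A=0$, $s=h_0$ and $J=J_0=h_0+e$. As targets take the $5^{h_0}$ vectors whose $m$th entry lies in $5^{-h_0}\mathbb Z\cap[0,1)$ and whose other entries vanish. In each case $|F|\le\Lambda=4t(J_0+1)b$. So the pair $(|F|,\hat F-\tau)$ takes at most

$$(\Lambda+1)\big(13^{t^2}(2\Lambda+3)\big)^t$$

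values. This is less than $5^{h_0}$ if $h_0$ is a sufficiently large constant multiple of $t^3$. Two targets then give the same pair. The difference $g_m$ of the corresponding multisets is symmetric, has $\ell_1$ norm at most $C^t$, and satisfies

$$\hat g_m(m)=k_m5^{-h_0},\qquad \hat g_m(m')=0\quad(0\le m'\le t,\ m'\ne m),$$

where $k_m$ is an integer with $0<|k_m|<5^{h_0}$. Set $c_0=5^{h_0}\prod_m|k_m|$, which is moderate.

Let $\alpha$ be as in (B). Then $\alpha/\hat g_m(m)$ lies in $5^{-h}\mathbb Z\cap[-1,1]$. The rational number $z^{jm}+z^{-jm}$ has denominator exactly $5^{jm}$ and absolute value at most $2$. Reducing the denominator successively for $j=h,\ldots,1$, we obtain

$$\frac\alpha{\hat g_m(m)}=d_0+\sum_{j=1}^hd_j(z^{jm}+z^{-jm}),$$

with integers $0\le d_j<5^m$ for $j\ge1$ and $|d_0|\le1+2h5^m$. Put

$$u_m=d_0[1]+\sum_{j=1}^hd_j([z^j]+[z^{-j}]),\qquad E_\alpha=\sum_{m=1}^tu_m*g_m ,$$

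where $*$ is convolution on $T$. The function $E_\alpha$ is symmetric, $\hat E_\alpha(0)=0$, and $\hat E_\alpha(m)=\alpha$ for $1\le m\le t$. Its $\ell_1$ norm is bounded by an integer $A\le C^th$ independent of $\alpha$. It is supported on the points $z^jw^k$ with $|j|\le J_0+h$ and $|k|<t$.

Let $F$ be given by the claim with this $A$, with $J=J_0+h$ and with $\tau=0$. Then (A) holds. Moreover $F\ge A$ on the support of $E_\alpha$, so $F_\alpha=F+E_\alpha$ is a multiset, and it satisfies (3.1). $\square$

For Lemma 3.2 we need one-dimensional quadrature formulas over $\mathbb Q_p$. Put

$$W=2^{4t}(2t)!,\qquad e_p=v_p(4Wt!),\qquad\kappa=2e_p+1 .$$

Since $p^{v_p(m!)}\le2^m$, we have $p^\kappa\le C^tp$ and $\kappa\le Ct$.

LEMMA A.1. *Let $p$ be a prime.*

(A) *There is an integer $s_p\le C^t$ with the following property. If $J\ge0$ and $\tau\in\mathbb Q_p^t$ satisfies $|\tau|_p\le p^{J-\kappa}$, then $\tau=(\sum_{i=1}^{s_p}y_i^j)_{j=1}^t$ for some $y_i\in\mathbb Q_p$ with $p^{J-\kappa}\le|y_i|_p\le p^J$.*

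(B) *Let $p=2$ or $p\equiv3\pmod4$. If $N\ge C^t$ and $v_p(N)\ge v_p(W)$, there is a $t$-design with repetitions of size $N$ on $S^1(\mathbb Q_p)$.*

PROOF. We use two standard results. The first is Hensel's lemma. Let $\Phi:\mathbb Z_p^k\to\mathbb Z_p^m$ be given by quotients of polynomials over $\mathbb Z_p$ whose denominators take unit values. If $\Phi'(s)\mathbb Z_p^k\supset p^{e}\mathbb Z_p^m$, then

$$\Phi(s+p^{e+1}\mathbb Z_p^k)\supset\Phi(s)+p^{2e+1}\mathbb Z_p^m .$$

The second is Weil's bound [12], [2]. If a polynomial $P$ of degree at most $t<p$ is nonconstant on the affine line, or on the conic $x^2+y^2=1$, then the sum of $e^{2\pi iP/p}$ over the $\mathbb F_p$-points of that curve has absolute value at most $C_0t\sqrt p$, with an absolute constant $C_0\ge2$. Call $p$ *large* if $p>(C_0t)^4$, and *small* otherwise. For large $p$ the bound is at most $p^{3/4}$, and $\kappa=1$. For small $p$ we have $p^\kappa\le C^t$.

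(A) By scaling we may assume $J=0$. If the derivative of $\sum_{j=1}^ta_jy^j$ is integral at $y=1,\ldots,t$, interpolation gives $(t-1)!\,ja_j\in\mathbb Z_p$. By duality, the Jacobian of the $t$ power sums at $(1,\ldots,t)$ satisfies the hypothesis of Hensel's lemma with $e=e_p$. It therefore suffices to extend the list $1,\ldots,t$ to a list whose power sums vanish modulo $p^\kappa$.

For small $p$, take $p^\kappa$ copies of the list. For large $p$, add $4t$ numbers from $\{1,\ldots,p\}$. By orthogonality of characters, the number of suitable choices is at least $p^{-t}(p^{4t}-(p^t-1)p^{3t})>0$. In both cases all the numbers have valuation at most $\kappa$, also after the correction by Hensel's lemma.

(B) Parametrize the circle by $e^{i\theta}=(1+2is)/(1-2is)$, and use the nodes $s=0,\ldots,2t$. The denominator $1+4s^2$ is a unit on $\mathbb Z_p$. Let $P$ be a trigonometric polynomial over $\mathbb Q_p$ of degree at most $t$ that is integral at the nodes. Then $(1+4s^2)^tP$ is a polynomial in $s$ of degree at most $2t$, and its coefficients lie in $((2t)!)^{-1}\mathbb Z_p$. Since

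$$\frac{s^k}{(1+4s^2)^t}=2^{-k}\sin^k\frac\theta2\,\cos^{2t-k}\frac\theta2 ,$$

the cosine and sine coefficients of $P$ lie in $W^{-1}\mathbb Z_p$.

This has two consequences. First, the weights $w_s$ of the interpolatory quadrature formula at the nodes lie in $W^{-1}\mathbb Z_p$. Second, $d\theta/ds=4/(1+4s^2)$, so if $P$ has mean zero and $dP/ds$ is integral at the nodes, then $4Wt!\,P$ has integral coefficients. By duality, Hensel's lemma applies at the nodes, with $e=e_p$, to the $2t$ sums of $\cos m\theta$ and $\sin m\theta$, $1\le m\le t$. It remains to find $N$ points, including the nodes, for which these sums vanish modulo $p^\kappa$.

For small $p$, give the node $s$ the multiplicity $n_s\in[1,p^\kappa]$ with $n_s\equiv Nw_s\pmod{p^\kappa}$. Since $\sum_sw_s=1$, we can increase $n_0$ by a multiple of $p^\kappa$ so that the total is $N$. For large $p$, add $k=N-2t-1\ge8t$ points of the conic over $\mathbb F_p$ and lift them to $\mathbb Z_p$. A suitable choice exists because $(p+1)^k>p^{2t}p^{3k/4}$. $\square$

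PROOF OF LEMMA 3.2. We first show that for every prime $p$ and every $K\ge1$ there are points $x_1=e_1,x_2,\ldots,x_N\in S^d(\mathbb Q_p)$ with

$$(A.2)\qquad |x_i|_p\le p^{K+t^C},\qquad\Big|\sum_if(x_i)\Big|_p\le p^{-K}.$$

For $d\ge2$ both cases below are $p$-adic versions of the product design of [6].

*Case 1: some $s\in\mathbb Z_p^d$ satisfies $\langle s,s\rangle=-1$.* This holds for $p\equiv1\pmod4$ if $d=1$, for odd $p$ if $d=2,3$, and for all $p$ if $d\ge4$. We have $\mathbb Z_p^d=\mathbb Z_ps\oplus s^\perp$, and we identify $s^\perp$ with $\mathbb Z_p^{d-1}$ by a basis. In the coordinates

$$x=\Big(\frac{\xi+\eta}2,\ \frac{\xi-\eta}2\,s+u\Big),\qquad u\perp s,$$

the sphere has the equation $\xi\eta+\langle u,u\rangle=1$. Write $N=N_1N_2$, where $N_1=N_2$ if $d\ge2$ and $N_2=1$ if $d=1$.

There is a multiset $U$ of $N_2$ vectors $u$, containing $0$, with $|u|_p\le p^{t^C}$ and

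$$(A.3)\qquad\sum_{u\in U}P(u)=N_2\,\mu(P)$$

for all polynomials $P$ in $u$ of degree at most $t$. This is trivial for $d=1$. For $d\ge2$, interpolate on the grid $\{0,\ldots,t\}^{d-1}$. For homogeneous $P$ of degree $j\in[1,t]$ this gives $N_2\mu(P)=\sum_\nu\tau_{\nu j}P(\nu)$, where $\nu$ runs over the grid and $|\tau_{\nu j}|_p\le p^{t^C}$. For each $\nu$, Lemma A.1(A) gives $s_p$ numbers $y$ with power sums $\tau_{\nu1},\ldots,\tau_{\nu t}$. Take all the vectors $y\nu$ and fill up with zeros.

For $J\ge\kappa$, Lemma A.1(A) also gives $s_p$ numbers $y$ with $p^{J-\kappa}\le|y|_p\le p^J$ whose first $t$ power sums all equal $2s_p-N_1$. Let $\Xi$ consist of these numbers, their inverses and $N_1-2s_p\ge1$ copies of $1$. Then

$$(A.4)\qquad\Big|\sum_{\xi\in\Xi}\xi^m\Big|_p\le p^{\kappa-J},\qquad1\le|m|\le t .$$

Take the $N$ points with $\xi\in\Xi$, $u\in U$ and $\eta=(1-\langle u,u\rangle)/\xi$. They include $e_1$. The sum over these points of a monomial $\xi^j\eta^kP(u)$ of degree at most $t$ is

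$$\sum_{\xi\in\Xi}\xi^{j-k}\ \sum_{u\in U}(1-\langle u,u\rangle)^kP(u).$$

If $j=k$, this is $N$ times the mean of the monomial, by (A.3). If $j\ne k$, the mean is zero by invariance under $(\xi,\eta)\mapsto(\lambda\xi,\eta/\lambda)$, and by (A.4) the sum has absolute value at most $p^{t^C-J}$. Choosing $J=K+t^C$ with a large enough $C$ proves (A.2).

*Case 2: either $d=1$ and $p\not\equiv1\pmod4$, or $d\in\{2,3\}$ and $p=2$.* Here all points of $S^d(\mathbb Q_p)$ satisfy $|x|_p\le2$, and the orthogonal group acts transitively on them by Witt's theorem. So it suffices to find any exact design with repetitions of size $N$. For $d=1$ this is Lemma A.1(B).

For $d=2,3$ we proceed inductively from a design $X'$ on $S^{d-1}(\mathbb Q_2)$ whose size is a power of two, at most $C^t$. Let $N_2\ge C^t$ be a power of two. The numbers $4^{-j}N_2\,\mu(x_{d+1}^j)$, $1\le j\le t$, lie in $2^\kappa\mathbb Z_2$. Apply Lemma A.1(A) with $J=0$, multiply the solution by $4$ and add zeros. This gives $N_2$ latitudes $u_i\in4\mathbb Z_2$ with

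$$\sum_iu_i^j=N_2\,\mu(x_{d+1}^j),\qquad 0\le j\le t.$$

Each $1-u_i^2$ has a square root $r_i$ in $\mathbb Z_2$. Consider the points $(r_ix',u_i)$ with $x'\in X'$. The average over them of a monomial with exponents $(\alpha,j)$ and degree at most $t$ is zero if $|\alpha|$ is odd. Otherwise it is the mean of $(x')^\alpha$ over $S^{d-1}$ multiplied by $\mu((1-x_{d+1}^2)^{|\alpha|/2}x_{d+1}^j)$. In both cases it equals the mean of the monomial over $S^d$. Since $a$ is large, we can take the final size to be $2^{at}$.

*Passage to rational points.* For each prime $p\ne5$ dividing $D$, take the points (A.2) with $K=v_p(D)$, and put $L_p=K+t^C$. Over $\mathbb R$, take a $t$-design of size $N$, which exists by [3], and rotate it so that $x_1=e_1$. We keep $x_1=e_1$ and approximate each other $x_i$ at all these places simultaneously.

Let $\sigma_u$ denote the reflection along $u$. The numbers $\langle x_i\pm e_1,x_i\pm e_1\rangle$ add up to $4$, so at each place one of them has absolute value at least $1/4$. Hence at each place $x_i=\sigma_u\sigma_{u'}e_1$, where $u=x_i\pm e_1$, $u'\in\{e_1,e_2\}$, and $\langle u,u\rangle$ has absolute value at least $1/4$.

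By the Chinese remainder theorem, the coordinates of $u$ and $u'$ can be approximated within $p^{-CtL_p}$ at each $p$ and within $\varepsilon/(CNt)$ over $\mathbb R$. We use fractions with denominator $5^k\prod_pp^{L_p}$, where $k$ is just large enough for the real approximation. Their heights are at most $(D/\varepsilon)^{t^C}$. The resulting point $\sigma_u\sigma_{u'}e_1$ is rational and satisfies a height bound of the same form. The vector $f(x_i)$ changes by at most $p^{-K}$ at $p$ and by at most $\varepsilon/N$ over $\mathbb R$. This proves the lemma. $\square$

PROOF OF THEOREM 3.4. (A) Let $p\equiv3\pmod4$ and $k=\lfloor t/(p+1)\rfloor$. The prime $p$ is inert in $\mathbb Z[i]$. So every $\zeta\in T$ is $p$-integral and satisfies $\zeta^{p+1}\equiv\zeta\bar\zeta=1\pmod p$. The trigonometric polynomial $|1-\zeta^{p+1}|^{2k}$ has degree at most $t$ and mean $\binom{2k}k$, and its values on $T$ are divisible by $p^{2k}$. Hence $p^{2k}$ divides $N\binom{2k}k$. A prime power dividing $\binom{2k}k$ is at most $2k\le t$, which gives the bound on $v_p(N)$. Summing over these primes $p<t$, and using (3.7) and Chebyshev's estimates, we obtain $\log N\ge t\log t-O(t)$.

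(B) Write $x=(x^{(1)},\ldots,x^{(d+1)})$. Put $u=(1+x^{(1)})/2$ if $d$ is even, and $u=(x^{(1)})^2+(x^{(2)})^2$ if $d$ is odd. Under the uniform distribution, $u$ has a beta distribution with positive integer parameters $(b_1,b_2)$, equal to $(d/2,d/2)$ or $(1,(d-1)/2)$ respectively. Its density is a polynomial of degree at most $d$ with integer coefficients. Let $k=\lfloor t/4\rfloor$, which we may assume positive. The design integrates all polynomials in $u$ of degree at most $2k$. Let $u_1,\ldots,u_N$ be the values of $u$ on the design.

Choose $\Phi\in\mathbb Z[X]$ of degree less than $2k$ with $\Phi\equiv0\pmod{X^k}$ and $\Phi\equiv1\pmod{(X-1)^k}$. Suppose that $h\ge1$ and that all $2^hu_i$ lie in $\mathbb Z_2$. Let $\nu$ be the number of odd values among them. Then

$$\nu\equiv\sum_i\Phi(2^hu_i)=N\mu(\Phi(2^hu))\pmod{2^k}.$$

The coefficients of $\Phi(2^hX)$ are divisible by $2^k$, and integrating a monomial against the density introduces only denominators up to $2k+d$. Therefore

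$$(A.5)\qquad|\nu|_2\le(2k+d)2^{-k}.$$

If some $u_i$ is not in $\mathbb Z_2$, take $h$ minimal. Then $1\le\nu\le N$, and (A.5) gives $N\ge2^k/(2k+d)$. Otherwise $2^k$ divides every $u_i^k(1-u_i)^k$ in $\mathbb Z_2$, and hence divides their sum

$$N\,\frac{B(b_1+k,b_2+k)}{B(b_1,b_2)},$$

where $B$ is the beta function. The reciprocals of both beta values are integers, so $2^k$ divides $N/B(b_1,b_2)$. In either case (B) follows.

(C) We apply (A.5) with $h=1$ to three orthogonal images of the design.

A rational point of $S^2$ has coordinates in $\mathbb Z_2$, exactly two of them even. The value $2u$ is odd precisely when the first coordinate is even. So the numbers $\nu$ for the three cyclic permutations of the coordinates add up to $2N$.

A rational point of $S^3$ either has coordinates in $\mathbb Z_2$, exactly one of them odd, or is half-integral, meaning that all four numbers $2x^{(j)}$ are odd. The value $2u$ lies in $\mathbb Z_2$ and is odd precisely in the second case. Regard the points as quaternions, and let $\omega=(-1+\mathbf i+\mathbf j+\mathbf k)/2$. If $x$ is not half-integral, then $\omega x$ is. Since $x+\omega x+\omega^2x=0$, an even number of these three points are half-integral, and hence exactly two. Again the three numbers $\nu$ add up to $2N$.

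In both cases (A.5) yields $|2N|_2\le(2k+d)2^{-k}$, which proves (C). $\square$
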